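\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lem}{\mathcal{L}}
\newcommand{\mean}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

\title{Straightening plane curves of slow area growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Abhyankar--Moh--Suzuki theorem, a non-singular contractible algebraic curve in $\C^2$ is a line up to an automorphism. For closed analytic curves this is false. We locate, up to a power of $\log\log R$, the rate of growth at which it breaks down. If the area of the curve in the ball of radius $R$ is $O(R^2\log R/(\log\log R)^7)$, then a holomorphic automorphism of $\C^2$ maps the curve onto a line. With the bound $O(R^2\log R\,(\log\log R)^2)$ there is a counterexample.
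\end{abstract}

\maketitle

\section{Introduction}

Let $Z\subset\C^2$ be a closed complex analytic curve and let $B_R$ be the ball of radius $R$ about the origin. The growth of $Z$ is measured by the non-decreasing function
\[
\Theta_Z(R)=\frac{\area(Z\cap B_R)}{\pi R^2}.
\]
It is bounded exactly when $Z$ is algebraic, by theorems of Bishop \cite{Bi} and Stoll \cite{Sto}. The curve is \emph{straightenable} if some holomorphic automorphism of $\C^2$ maps it onto $\C\times\{0\}$. Such a curve is non-singular and contractible.

Abhyankar and Moh \cite{AM75} and Suzuki \cite{Su} proved the converse for algebraic curves. Proofs based on the link cut out by a large sphere were given by Rudolph \cite{Ru} and Neumann and Rudolph \cite{NR}. For transcendental curves the converse fails. The unit disc embeds properly in $\C^2$ \cite{Ste}, and it can be knotted \cite{BKW}. Forstneri\v c, Globevnik and Rosay \cite{FGR} found non-straightenable proper embeddings of $\C$ itself; see also \cite{BF} and the survey \cite{FK}.

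This leaves the problem of finding the rate of growth up to which the Abhyankar--Moh--Suzuki theorem holds. We know of no published result that allows $\Theta_Z$ to be unbounded. Our answer is that the critical rate is logarithmic.

\begin{theorem}\label{main1}
Let $Z\subset\C^2$ be a closed, non-singular, contractible complex curve with
\begin{equation}\label{eq:area}
\Theta_Z(R)=O\left(\frac{\log R}{(\log\log R)^7}\right).
\end{equation}
Then $Z$ is straightenable.
\end{theorem}

\begin{theorem}\label{main2}
There is a closed, non-singular, contractible complex curve $Z\subset\C^2$ with
$\Theta_Z(R)=O\big(\log R\,(\log\log R)^2\big)$ which is biholomorphic to the unit disc, and hence is not straightenable.
\end{theorem}

Thus the Abhyankar--Moh--Suzuki theorem holds for curves with $\Theta_Z(R)=O((\log R)^\alpha)$ if $\alpha<1$, and fails if $\alpha>1$. We deduce Theorem~\ref{main1} from a statement about entire functions. Write $\|F\|_R=\sup_{B_R}|F|$.

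\begin{theorem}\label{main3}
Let $F$ be an entire function on $\C^2$ with
\begin{equation}\label{eq:growth}
\log\|F\|_R=O\left(\frac{(\log R)^2}{(\log\log R)^7}\right).
\end{equation}
If $F^{-1}(0)$ is contractible and $dF$ has no zero on it, then $F$ is a component of a holomorphic automorphism of $\C^2$.
\end{theorem}

As in the algebraic case, the idea is to lower the degree of the curve by triangular automorphisms. A transcendental curve has no degree and no link at infinity, so we follow a piece of it as the radius grows. Over a disc $|x|<X$ this piece has some number $k$ of sheets, and its boundary is a closed braid. New sheets join it all the time, and we do not assume that the braid stays the same for long.

What we follow instead are the critical values of the polynomial in $y$ that defines the piece. Two facts constrain them. Since the piece is a disc, their product vanishes only $k-1$ times, so it grows slowly with $X$. Since the boundary is connected, none of them can decrease much when $X$ grows. We prove the second fact with the approximate roots of Abhyankar and Moh \cite{AM73} and the maximum principle. Together the two facts show that a shear lowers the degree by a definite factor. This is Theorem~\ref{th:reduction}, the technical core of the paper. Iterating it, we find that $F$ is a limit of components of polynomial automorphisms. A theorem of Nishino \cite{Ni2,Ni3} then finishes the proof. The algebraic Abhyankar--Moh--Suzuki theorem is not used.

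\begin{remark}
We do not decide the case $\alpha=1$. Also, the threshold is sharp for contractible curves, but the counterexample is a disc. Curves biholomorphic to $\C$ might remain straightenable at faster rates.
\end{remark}

The paper is arranged as follows. Section~\ref{sec:growth} fixes notation and collects facts on growth. Section~\ref{sec:lemniscates} studies families of polynomials over one circle. In Section~\ref{sec:reduction} the radius of the circle varies, and we prove the reduction theorem. Theorems~\ref{main1} and~\ref{main3} are proved in Section~\ref{sec:straight}, and Theorem~\ref{main2} in Section~\ref{sec:disc}. Four technical lemmas are stated where they are needed and proved in Section~\ref{sec:proofs}.

\section{Curves and functions of slow growth}\label{sec:growth}

\subsection{Notation}

We write $\Delta_r=\{x\in\C:|x|<r\}$. The letters $C$ and $c$ in estimates denote positive constants. They are absolute in Sections~\ref{sec:lemniscates} and~\ref{sec:reduction}, and may depend on the given curve or function elsewhere.

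For a subharmonic function $u$, let $\mean{u}_r$ be its mean and $\osc_r u$ its oscillation on the circle $|x|=r$. Let $\mu_u(r)$ be its Riesz mass in $\Delta_r$, normalized so that $\log|x|$ has mass one. Jensen's formula gives, for $s>0$,
\begin{equation}\label{eq:jensen}
s\,\mu_u(Xe^{-s})\le \mean{u}_X-\mean{u}_{Xe^{-s}}\le s\,\mu_u(X).
\end{equation}
We will use the following version of the classical minimum modulus estimates.

\begin{lemma}\label{lem:circle}
Let $u_1,\dots,u_n$ be subharmonic near $\overline\Delta_X$, with $\mu_{u_j}(X)\le E$ and $\max_{|x|=X}u_j-\mean{u_j}_X\le T$. Let $M\ge2$. Then for a set of radii $r\in[Xe^{-M},Xe^{-M/2}]$ of positive measure,
\[
\sum_j\osc_r u_j\le n\big(10E/M+5Te^{-M/2}\big).
\]
\end{lemma}

The proof is in Section~\ref{pf:circle}.

\subsection{Area and conformal type}

\begin{lemma}\label{lem:lelong}
A curve satisfying \eqref{eq:area} is the zero divisor of an entire function satisfying \eqref{eq:growth}. Conversely, every fibre $Z$ of a non-constant entire function $F$ satisfies $\Theta_Z(R)\log R\le\log\|F\|_{R^2}+O(1)$.
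\end{lemma}

\begin{proof}
Both growth conditions are invariant under translations, so for the first claim we may assume $0\notin Z$. Lelong's canonical product of genus zero \cite{Le}, \cite[Chapter~3]{LG} is an entire function $F$ with divisor $Z$ and
\[
\log\|F\|_R\le C\int_0^R\frac{\Theta_Z(s)}{s}\,ds+CR\int_R^\infty\frac{\Theta_Z(s)}{s^2}\,ds .
\]
This gives \eqref{eq:growth}. The second claim is the Lelong--Jensen formula between the spheres of radii $R$ and $R^2$.
\end{proof}

\begin{lemma}\label{lem:type}
Let $Z$ be closed, non-singular and contractible, and satisfy \eqref{eq:area}. Then there is a biholomorphism $\varphi\colon\C\to Z$, and for large $R$ we have $\|\varphi(t)\|<R$ whenever $\log|t|\le c(\log\log R)^7$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a uniformization of $Z$ by $\C$ or by $\Delta_2$. Let $V$ be the component of $\varphi^{-1}(B_R)$ containing $\overline\Delta_1$. It is simply connected by the maximum principle. Consider the metric $\|d\varphi\|/\|\varphi\|$ on the set $\sqrt R\le\|\varphi\|\le R$. Its area is at most $C\Theta_Z(R)\log R$, and paths from $\overline\Delta_1$ to $\partial V$ have length at least $\frac12\log R$. So the extremal length of these paths is at least $c(\log\log R)^7$. By Gr\"otzsch's theorem \cite[Chapter~4]{Ah} it is at most $\frac1{2\pi}\log 4r$, where $r$ is the distance from $0$ to $\partial V$. Both claims follow.
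\end{proof}

\subsection{Limits of coordinates}

A \emph{coordinate polynomial} is a component of a polynomial automorphism of $\C^2$.

\begin{lemma}\label{lem:limit}
Let $F$ be a locally uniform limit of coordinate polynomials $P_m$, and let $a$ be a regular value of $F$. Then every component $S$ of $F^{-1}(a)$ is simply connected.
\end{lemma}

\begin{proof}
By the implicit function theorem, a smooth loop in $S$ is a $C^1$ limit of loops in the curves $P_m^{-1}(a)\cong\C$. Hence every holomorphic $1$-form on $\C^2$ has zero integral over it. Holomorphic $1$-forms on $S$ extend to $\C^2$ by Cartan's Theorem~B, and they span $H^1(S;\C)$. Thus $H^1(S;\C)=0$, and the free group $\pi_1(S)$ is trivial.
\end{proof}

\begin{theorem}[Nishino \cite{Ni2,Ni3}]\label{th:nishino}
Let $F$ be a non-constant entire function on $\C^2$. Suppose that the values $a$ for which $F^{-1}(a)$ has an irreducible component biholomorphic to $\C$ form a set of positive logarithmic capacity. Then $F=h\circ G$, where $G$ is a component of a holomorphic automorphism of $\C^2$ and $h$ is an entire function of one variable.
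\end{theorem}

\section{Lemniscates over a circle}\label{sec:lemniscates}

\subsection{Critical levels}

Let $P(y)=\prod_{i=1}^n(y-y_i)$. Its \emph{critical levels} $v_1\ge\dots\ge v_{n-1}$ are the values of $\log|P|$ at the zeros of $P'$, listed with multiplicity. Their sum is $\log|\operatorname{Disc}P|-n\log n$. The \emph{lemniscate} $\lem_P(\lambda)=\{\log|P|\le\lambda\}$ has
\[
N_P(\lambda)=1+\#\{i:v_i>\lambda\}
\]
components. The \emph{degree} of a component is the number of roots in it. For $p\in\C$ and $s\in\R$, put
\[
I_P(p,s)=\sum_{i=1}^n\max\big(s,\log|y_i-p|\big).
\]

\begin{lemma}\label{lem:continuum}
If $K$ is compact and connected, $p\in K$ and $\max_{y\in K}|y-p|=e^s$, then
\[
I_P(p,s)-2n\le\max_K\log|P|\le I_P(p,s)+n .
\]
\end{lemma}

\begin{proof}
The upper bound is the triangle inequality. Put $r_i=|y_i-p|$. For every $r\in[0,e^s]$ the set $K$ has a point at distance $r$ from $p$, and there $|P|\ge\prod|r-r_i|$. The average of $\log|r-r_i|$ over $r\in[0,e^s]$ is at least $\max(s,\log r_i)-1-\log2$.
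\end{proof}

Since $I_P(p,s)\ge ns$, we get
\begin{equation}\label{eq:diam}
\diam K\le 2e^{2+\lambda/n}\quad\text{for every component $K$ of }\lem_P(\lambda).
\end{equation}
For $n\ge2$, let $D$ be the largest distance from a root to the barycentre of the roots. The set $\lem_P(v_1)$ is connected, and the zeros of $P'$ lie in the convex hull of the roots. Hence
\begin{equation}\label{eq:D}
|v_1-n\log D|\le3n .
\end{equation}

\subsection{Approximate roots}

\begin{definition}
Let $P(x,y)$ be monic in $y$, with coefficients continuous on a circle $|x|=X$.
\begin{itemize}
\item $P$ is a \emph{connected braid} if every $P(x,\cdot)$ has simple roots and the monodromy around the circle permutes them transitively.
\item A level $\lambda$ is \emph{regular} if it is not a critical level of $P(x,\cdot)$ for any $x$ on the circle.
\item The regular levels are \emph{$H$-dense above $\lambda_0$} if every open interval of length $H$ in $(\lambda_0,\infty)$ contains one.
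\end{itemize}
\end{definition}

At a regular level the lemniscate moves by an isotopy as $x$ goes round the circle. So for a connected braid all its components, for all $x$, have the same degree. The next lemma carries this information inside the circle.

\begin{lemma}\label{lem:root}
Let $W(x,y)$ be monic of degree $k$ in $y$, with coefficients holomorphic near $\overline\Delta_X$, and a connected braid over $|x|=X$. Let $\lambda$ be a regular level whose components have degree $d$. Put $\Gamma=k\log(100k^3)$. Then the winding number of $W$ along any loop in
\[
\Omega=\{(x,y):|x|\le X,\ \log|W(x,y)|\ge\lambda+\Gamma\}
\]
is divisible by $d$. In particular, for $|x|\le X$ and $\lambda'\ge\lambda+\Gamma$, every component of $\lem_{W(x,\cdot)}(\lambda')$ has degree divisible by $d$.
\end{lemma}

\begin{proof}
Let $z(x,y)$ be the polynomial part of the expansion of $W^{1/d}=y^{k/d}+\cdots$ at $y=\infty$. This is the approximate root of \cite{AM73}. Its coefficients are polynomials in those of $W$, so they are holomorphic near $\overline\Delta_X$.

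Let $(x,y)\in\Omega$ with $|x|=X$, and put $\lem=\lem_{W(x,\cdot)}(\lambda)$. Each component of $\lem$ has degree $d$, so $W^{1/d}$ is single-valued outside $\lem$. By Cauchy's formula,
\[
|W^{1/d}(x,y)-z(x,y)|\le\frac{e^{\lambda/d}}{2\pi}\int_{\partial\lem}\frac{|d\eta|}{|\eta-y|}.
\]
Take a component $K$ of $\lem$ and a root $p\in K$, and let $e^s=\max_{\eta\in K}|\eta-p|$. Within distance $2e^s$ of $p$, Lemma~\ref{lem:continuum} gives $\log|W|\le I_W(p,s)+k\log3<\lambda+4k<\lambda+\Gamma$. So $y$ is at distance at least $e^s$ from $K$. A real line meets $\partial K$ in at most $2k$ points, so $\partial K$ has length at most $2\pi ke^s$ by Crofton's formula. Therefore
\[
|W^{1/d}-z|\le k^2e^{\lambda/d}\le |W|^{1/d}/(100k),
\]
and $|z^d-W|\le|W|/2$ at $(x,y)$.

For $\log|a|\ge\lambda+\Gamma$ the curve $\{W=a,\ |x|\le X\}$ is compact, with boundary over $|x|=X$. The maximum principle for $z^d-a$ on these curves shows that $|z^d-W|\le|W|/2$ on all of $\Omega$. Thus $W$ and $z^d$ have the same winding number along every loop in $\Omega$. For the last claim, take a loop closely surrounding the given component.
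\end{proof}

\subsection{Passing to a factor}

We will first find regular levels for a polynomial whose braid need not be connected, and then pass to one component of the braid.

\begin{lemma}\label{lem:factor}
Let $P$ be a family of monic polynomials of degree $n$ over a circle, and let $Q$ be a monic factor of degree $k$ which is a connected braid. Suppose that the regular levels of $P$ are $H$-dense above $\lambda_0$, where $H\ge n$. Then the regular levels of $Q$ are $CH(\log3n)^2$-dense above $k\lambda_0/n$.
\end{lemma}

The proof is in Section~\ref{pf:factor}.

\section{Changes of the lemniscates with the radius}\label{sec:reduction}

\subsection{The pieces of an embedded line}\label{sec:pieces}

Let $(f,g)\colon\C\to\C^2$ be an injective holomorphic immersion, with $f$ non-constant and $f(0)=0$. Let $U_X$ be the component of $\{|f|<X\}$ containing $0$, and assume that it is bounded. It is simply connected, and $f\colon U_X\to\Delta_X$ is proper of some degree $k(X)$. For $|x|<X$ put
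\[
W_X(x,y)=\prod_{t\in U_X,\ f(t)=x}\big(y-g(t)\big),
\]
counting the points $t$ with multiplicity. Let $a_X(x)$ be the barycentre of the roots of $W_X(x,\cdot)$. Both functions are holomorphic.

Call $X$ \emph{generic} if it is not the modulus of a critical value of $f$. Then $W_X$ extends holomorphically across $|x|=X$. It is a connected braid there, because $\partial U_X$ is a single circle.

Since $(f,g)$ is an injective immersion, the zeros of the discriminant of $W_X$ come only from critical points of $f$ and have the same multiplicities. By the Riemann--Hurwitz formula,
\begin{equation}\label{eq:disc}
\text{the discriminant of $W_X$ has $k(X)-1$ zeros in $\Delta_X$.}
\end{equation}

\subsection{The reduction theorem}

When $\log X$ increases by $M$, the size of $f$ on $U_X$ is multiplied by $e^M$. We show that, after a shear, the size of $g$ is multiplied by at most $e^{0.9M}$.

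\begin{theorem}\label{th:reduction}
Let $R$ be larger than an absolute constant and put $\ell=\log\log R$. Let $X_-<X_+$, with $U_{X_+}$ bounded, and put $n=k(X_+)$ and $M=n\ell^3$. Assume that:
\begin{itemize}
\item[(a)] $2\le n\le3\log R$, $\ k(X_-)\ge0.99n$, and $\log(X_+/X_-)\ge20\ell M$;
\item[(b)] $|g|\le R^2$ on $U_{X_+}$;
\item[(c)] there is a loop in $\Delta_{X_-}\times\C$ on which, for every $X\in[X_-,X_+]$, the function $W_X$ has winding number one and $|W_X|\ge R^{-3n}$.
\end{itemize}
Then there is a generic $X\in[X_-e^M,X_+]$ such that $w=g-a_X\circ f$ satisfies
\[
\sup_{U_X}|w|\le e^{0.9M}\diam w(U_{Xe^{-M}}).
\]
\end{theorem}

\begin{proof}
The symbol $o(\cdot)$ refers to $R\to\infty$ and is uniform in all other data. Put $T=(\log R)^4=e^{4\ell}$. All the degrees $k(X)$ that occur lie in $[0.99n,n]$, so they are at least $2$.

\smallskip
\textbf{Step 1.} \emph{Subharmonic functions.}

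Let $X$ be generic and let $v_i(x)$ be the critical levels of $W_X(x,\cdot)$. The products of $j$ critical values are the roots of a monic polynomial with coefficients holomorphic in $x$. Hence $v_1+\dots+v_j$ is subharmonic, and so is
\[
u_j=\sum_{i\le j}\max(v_i,-T)=\max_{0\le i\le j}\big(v_1+\dots+v_i-(j-i)T\big).
\]
Define $E(X)=\max_j\mu_{u_j}(Xe^{-M})$. By (b) we have $|u_j|\le nT$, so $E(X)\le T$ by \eqref{eq:jensen}.

\smallskip
\textbf{Step 2.} \emph{A good circle.}

Let $X\in[X_-e^{3M},X_+]$ be generic. We claim that there are a generic $X'\in[Xe^{-2M},Xe^{-M}]$ and a number
\begin{equation}\label{eq:H}
H\le Cn\ell^2\big(1+E(X)/M\big)
\end{equation}
with the following properties. Here $W=W_{X'}$, $k=k(X')$, and $N(x,\lambda)=N_{W(x,\cdot)}(\lambda)$.
\begin{itemize}
\item[(i)] On $|x|=X'$ all critical levels of $W$ exceed $-T$.
\item[(ii)] For every $\lambda\in\R$ and $|x'|=X'$ there is a divisor $N$ of $k$, with $N\le N(x',\lambda)$, such that for all $|x|\le X'$ every component of $\lem_{W(x,\cdot)}(\lambda+H)$ has degree divisible by $k/N$.
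\end{itemize}

Apply Lemma~\ref{lem:circle} to the functions $u_j$ on the disc of radius $Xe^{-M}$. It gives a generic $X'$ with $\sum_j\osc_{X'}u_j\le Cn(1+E(X)/M)$. The sum of the oscillations of the functions $\max(v_j,-T)=u_j-u_{j-1}$ is at most twice as large. So, over $|x|=X'$, the regular levels of $W_X$ are $Cn(1+E(X)/M)$-dense above $-T$.

Over this circle $W$ is a factor of $W_X$ and a connected braid. By Lemma~\ref{lem:factor}, its regular levels are $H'$-dense above $-T/2$, where $H'=Cn\ell^2(1+E(X)/M)$. Note that $H'=o(T)$ by Step~1.

Choose a regular level $\lambda_1\in(-T/2,-T/3)$ of $W$. The loop in (c) lies in the set $\Omega$ of Lemma~\ref{lem:root} for this level. Its winding number is one, so the components at level $\lambda_1$ have degree one. Thus all critical levels on the circle exceed $\lambda_1$. This proves (i), and shows that the regular levels of $W$ are $H'$-dense in all of $\R$.

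For (ii), choose a regular level $\lambda'\in(\lambda,\lambda+H')$, put $N=N(x',\lambda')$, and apply Lemma~\ref{lem:root} with $d=k/N$. We can take $H=H'+k\log(100k^3)$.

\smallskip
\textbf{Step 3.} \emph{Improving the circle.}

From now on $v_i$ denotes the critical levels of $W=W_{X'}$. By (ii) we have $N(x,\lambda+H)\le N(x',\lambda)$. Taking $\lambda=v_j(x')$ gives an approximate maximum principle for each level separately:
\begin{equation}\label{eq:max}
v_j(x)\le v_j(x')+H\qquad\text{for }|x|\le X'=|x'|.
\end{equation}
By \eqref{eq:disc} and \eqref{eq:jensen}, the mean of $\sum_iv_i$ drops by at most $ks$ from radius $X'$ to radius $X'e^{-s}$. By \eqref{eq:max}, the mean of a single $v_i$ rises by at most $H$. Hence, for every $j$,
\begin{equation}\label{eq:drop}
\mean{v_1+\dots+v_j}_{X'}-\mean{v_1+\dots+v_j}_{X'e^{-s}}\le ks+kH .
\end{equation}
By (i), the same bound holds for the truncated sums. Using \eqref{eq:jensen} and \eqref{eq:H} we get
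\[
E(X')\le n+nH/M\le 2n+E(X)/2 .
\]

Start from a generic radius in $[X_+/e,X_+]$ and apply Step~2 repeatedly. After $\lceil6\ell\rceil$ applications we have $E\le4n+2^{-6\ell}T\le5n$. One more application gives a radius $X'$ satisfying (ii) with
\[
H\le Cn\ell^2=o(M).
\]
By (a) there is room for all these steps, and $X'e^{-M}\ge X_-$. We show that this $X'$ is the required radius.

\smallskip
\textbf{Step 4.} \emph{Normalization.}

Fix a point $x'$ with $|x'|=X'$ at which $\sum_iv_i$ is at most its mean over that circle. Assumptions (b) and (c) are no longer needed, so we may multiply $g$ by a constant to arrange $v_1(x')=0$. Let $D(x)$ be the largest distance from $a_{X'}(x)$ to a root of $W(x,\cdot)$. By \eqref{eq:D} and \eqref{eq:max},
\[
\sup_{U_{X'}}|w|=\sup_{|x|<X'}D(x)\le e^{o(M)} .
\]
Over each $x$ with $|x|=X'e^{-M}$, at least $0.99k$ roots come from the closure of $U_{X'e^{-M}}$. So it is enough to find an $x$ on this inner circle with the following property:
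\begin{equation}\label{eq:goal}
\text{any $0.99k$ or more roots of $W(x,\cdot)$ form a set of diameter at least $e^{-0.89M}$.}
\end{equation}

\smallskip
\textbf{Step 5.} \emph{The case where $k\ge3$ and $v_2(x')\ge-0.7kM$.}

Choose $x$ on the inner circle at which $\sum_iv_i$ is at least its mean over that circle. The function $J(\lambda)=N(x',\lambda)-N(x,\lambda+H)$ is non-negative. By \eqref{eq:disc},
\[
\int_\R J(\lambda)\,d\lambda=\sum_i\big(v_i(x')-v_i(x)+H\big)\le(1+o(1))kM .
\]
Suppose that \eqref{eq:goal} fails. On the disc of radius $e^{-0.89M}$ about one of the clustered roots we then have $\log|W|\le-0.99\cdot0.89\,kM+o(kM)<-0.88kM$. So for $\lambda\ge-0.88kM$, one component at level $\lambda+H$ contains at least $0.99k$ roots. By (ii) each of the others contains at least $k/N(x',\lambda)$ roots. Therefore
\[
N(x,\lambda+H)\le1+\lfloor0.01\,N(x',\lambda)\rfloor .
\]
Now $N(x',\lambda)\ge2$ for $\lambda<0$, and $N(x',\lambda)\ge3$ for $\lambda<-0.7kM$. It follows that $J\ge1$ on $[-0.88kM,0)$ and $J\ge2$ on $[-0.88kM,-0.7kM)$. Thus $\int J\ge1.06kM$, a contradiction.

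\smallskip
\textbf{Step 6.} \emph{The case where $k=2$ or $v_2(x')<-0.7kM$.}

Here $N(x',-0.7kM)=2$. Put $\rho=e^{-0.69M}$. By (ii) and \eqref{eq:diam}, for every $|x|\le X'$ the roots form either one cluster or two clusters of $k/2$ roots, and each cluster has diameter at most $\rho$.

If $D(x)\ge100\rho$, there are two clusters. Their barycentres are $a_{X'}(x)\pm b$ with $|b|\ge0.99D(x)$, and the distance between them is at least $D(x)$. Writing $y_i(x)$ for the roots, put
\[
q(x)=\frac1k\sum_i\big(y_i(x)-a_{X'}(x)\big)^2 .
\]
This function is holomorphic and $|q|\le D^2$. Where $D\ge100\rho$, it satisfies $|q-b^2|\le\rho^2$, and so $|q|\ge D^2/2$.

By \eqref{eq:max} and \eqref{eq:drop}, $\mean{v_1}_{X'e^{-s}}\ge-ks-o(kM)$. By \eqref{eq:drop} and \eqref{eq:jensen}, $\mu_{v_1}(X'e^{-M/16})\le2k$. Apply Lemma~\ref{lem:circle} to $v_1$ on the disc of radius $X'e^{-M/16}$, with $M/8$ in place of $M$. We obtain $s\in[M/8,3M/16]$ such that $X'e^{-s}$ is generic and $\osc_{X'e^{-s}}v_1\le k$. On this middle circle,
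\[
\log D\ge-s-o(M)>\log(100\rho).
\]

The boundary of $U_{X'e^{-s}}$ is connected and has more than $k/2$ sheets. So the monodromy along the middle circle exchanges the two clusters, that is, it changes the sign of $b$. Hence the number $\omega$ of zeros of $q$ inside the middle circle is odd. By \eqref{eq:jensen},
\[
\omega s\le\mean{\log|q|}_{X'}-\mean{\log|q|}_{X'e^{-s}}\le2s+o(M),
\]
so $\omega=1$. Using \eqref{eq:jensen} once more,
\[
\mean{\log|q|}_{X'e^{-M}}\ge-2s-(M-s)-o(M)\ge-1.2M .
\]
Thus $D(x)\ge e^{-0.6M}$ at some point $x$ of the inner circle. Any $0.99k$ roots over $x$ meet both clusters, which proves \eqref{eq:goal}.
\end{proof}

\section{Straightening}\label{sec:straight}

In this section $F$ is as in Theorem~\ref{main3} and $Z=F^{-1}(0)$. After a translation and a scaling we may assume $F(0)=1$. By Lemma~\ref{lem:lelong} the curve $Z$ satisfies \eqref{eq:area}; let $\varphi\colon\C\to Z$ be given by Lemma~\ref{lem:type}. Fix a small linear disc whose closure meets $Z$ only at its centre $\varphi(0)$, transversally. Let $\gamma$ be its boundary.

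\subsection{Two preliminary lemmas}

For a non-constant entire function $f$ with $f(0)=0$, put
\[
m_f(\sigma)=\log\max_{|t|=e^\sigma}|f(t)| .
\]
This function is convex, and its right derivative $\nu_f$ is at least $1$. The quantity $\nu_f$ will play the part of the degree. The first lemma produces radii satisfying assumption (a) of Theorem~\ref{th:reduction}.

\begin{lemma}\label{lem:window}
Let $\Lambda$ be larger than an absolute constant. Suppose that $\nu_f(\tau)\le\kappa$ and $\tau-\sigma\ge(1+1000\log\kappa)\Lambda$. Then there are $X_-<X_+$ such that $\log X_-\ge m_f(\sigma)+1$ and
\[
\overline\Delta_{e^\sigma}\subset U_{X_-}\subset U_{X_+}\subset\Delta_{e^\tau},
\]
and such that $n=k(X_+)$ satisfies $n\le1.01\kappa$, $\ k(X_-)\ge0.99n$ and $\log(X_+/X_-)\ge n\Lambda/2$.
\end{lemma}

The second lemma compares $F$ with the defining function of a large piece of $Z$.

\begin{lemma}\label{lem:divisor}
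Let $r\ge T\ge4$. Let $W$ be a holomorphic function on $B_r$ that divides $F$, with $|W|\le e^T|W(0)|$. Suppose that $F/W$ has no zero in $B_s$, where $s\le r$. Then
\[
|W|\le e^{C(\log r)^2}|W(0)|\quad\text{on }B_{r/T}.
\]
Moreover, $W/W(0)$ tends to $F$ uniformly on compact sets as $s\to\infty$ and $r/T\to\infty$.
\end{lemma}

These are proved in Sections~\ref{pf:window} and~\ref{pf:divisor}.

\subsection{Iterating the reduction}

\begin{proposition}\label{prop:limit}
$F$ is a locally uniform limit of coordinate polynomials.
\end{proposition}

\begin{proof}
For each large $R$ we construct a coordinate polynomial, and these tend to $F$ as $R\to\infty$. Put $\ell=\log\log R$, $T=e^{4\ell}$ and $L=10^5\ell^5$. With $c$ as in Lemma~\ref{lem:type}, define
\[
\sigma_j=(2j+1)L,\qquad\tau_j=c\ell^7-1-jL,\qquad R_j=e^{60\ell^2}T^{-j},\qquad\kappa_j=2(0.92)^j\log R .
\]

\smallskip
\textbf{Step 1.} \emph{The inductive statement.}

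At stage $j$ we have a polynomial automorphism $\Phi_j=(x_j,y_j)$ with Jacobian $\pm1$. The function $f_j=x_j\circ\varphi$ is non-constant and vanishes at $0$, and:
\begin{itemize}
\item[(1)] $|x_j|,|y_j|\le2\cdot5^jR$ on $B_{R_j}$ and on $\varphi(\Delta_{e^{\tau_j}})$;
\item[(2)] $\nu_{f_j}(\tau_j)\le\kappa_j$;
\item[(3)] $\log|x_j|\le m_{f_j}(\sigma_j)$ on $B_{R_j}$.
\end{itemize}
For $\Phi_0$ take a translation sending $\varphi(0)$ to $0$, followed if necessary by the exchange of the coordinates. Then (1) follows from Lemma~\ref{lem:type}. So does (2), because $\nu_{f_0}(\tau_0)\le m_{f_0}(\tau_0+1)-m_{f_0}(\tau_0)\le\log2R$. Property (3) holds because $m_{f_0}(L)\ge L+m_{f_0}(0)$.

We will show that at each stage we either obtain the desired polynomial or pass to the next stage. Since $\nu_{f_j}\ge1$, property (2) forces $j\le13\ell$, so the process stops. For such $j$ and large $R$,
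\[
\sigma_j+L\le\tau_j-L,\qquad 2\cdot5^j\le\sqrt R,\qquad R_j/T\ge e^{\ell^2}.
\]

\smallskip
\textbf{Step 2.} \emph{Defining functions of the pieces.}

Use the notation of Section~\ref{sec:pieces} for $(f,g)=\Phi_j\circ\varphi$. Apply Lemma~\ref{lem:window} with $\Lambda=40\ell^4$ and $\kappa=\kappa_j$ to two intervals: the \emph{lower} one $[\sigma_j,\sigma_j+L]$ and the \emph{upper} one $[\tau_j-L,\tau_j]$. Let $X$ lie in one of the two resulting ranges of radii, and put $W=W_X\circ\Phi_j$ and $k=k(X)$. Note that $k\le3\log R$.

By (3), $|x_j|\le X/e$ on $B_{R_j}$. So $W$ is holomorphic on this ball, and its divisor there is the part of $\varphi(U_X)$ in the ball. Hence $W$ divides $F$ and has winding number one on $\gamma$. Since $U_X\supset\Delta_{e^L}$ and $\varphi$ is proper, $F/W$ has no zero in a ball whose radius tends to infinity with $R$.

The set $\gamma\cup\{0\}$ has a fixed neighbourhood disjoint from $Z$. On it, $d\Phi_j$ and its inverse have norm at most $R^2$, by (1), Cauchy's estimates and the Jacobian condition. So $\Phi_j(\gamma\cup\{0\})$ is at distance at least $R^{-3}$ from $\Phi_j(Z)$. Therefore
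\begin{equation}\label{eq:lower}
|W|\ge R^{-3k}\quad\text{on }\gamma\cup\{0\}.
\end{equation}
Also $|W|\le(2R^2)^k$ on $B_{R_j}$, so Lemma~\ref{lem:divisor} applies with $r=R_j$. It shows that $W/W(0)$ tends to $F$ as $R\to\infty$, uniformly in $j$ and $X$. In particular $|W|\ge c|W(0)|$ on $\gamma$, and
\begin{equation}\label{eq:harnack}
\sup_{B_{R_{j+1}}}|W|\le e^{C\ell^4}\min_\gamma|W| .
\end{equation}

\smallskip
\textbf{Step 3.} \emph{Stopping.}

Fix a radius in the lower range. Let $U^-$, $W^-$ and $k^-$ be the corresponding domain, function and degree. If $k^-=1$, then $W^-=y_j-b(x_j)$ with $b$ holomorphic on a disc. Replacing $b$ by a Taylor polynomial, we approximate $W^-/W^-(0)$ on $B_{R_j}$ by a coordinate polynomial, within $1/R$. By Step~2 this is the desired polynomial. So assume $k^-\ge2$.

\smallskip
\textbf{Step 4.} \emph{The next automorphism.}

The upper range satisfies the assumptions of Theorem~\ref{th:reduction}. Indeed, (a) follows from Lemma~\ref{lem:window} and $n\ge k^-\ge2$, (b) follows from (1), and (c) holds for the loop $\Phi_j(\gamma)$ by \eqref{eq:lower}. Let $X$ be the radius given by that theorem. Choose a polynomial $b$, within distance $1$ of $a_X$ on $\overline\Delta_X$, and so close to it that $w=g-b\circ f$ satisfies
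\begin{equation}\label{eq:gain}
0<\sup_{U_X}|w|\le2e^{0.9M}\diam w(U_{Xe^{-M}}).
\end{equation}
Put
\[
x_{j+1}=y_j-b(x_j)-w(0),\qquad y_{j+1}=x_j .
\]
Then $f_{j+1}=w-w(0)$ is non-constant. Property (1) at stage $j+1$ holds because $|x_j|<X$ on $B_{R_j}$ and $\Delta_{e^{\tau_{j+1}}}\subset U_X\subset\Delta_{e^{\tau_j}}$.

\smallskip
\textbf{Step 5.} \emph{The degree drops.}

Consider the ring domain $U_X\setminus\overline{U_{Xe^{-M}}}$, with the metric $|df/f|$ on the part where $|f|\ge Xe^{-M}$. The area is at most $2\pi nM$, and paths joining the two boundary components have length at least $M$. So the modulus is at least $M/(2\pi n)=\ell^3/(2\pi)$. By Teichm\"uller's theorem \cite[Chapter~4]{Ah}, the ring contains a round annulus $e^{s_1}<|t|<e^{s_2}$ that separates its boundary components, with $s_2-s_1\ge\ell^3-C$. We have $s_1\ge\tau_{j+1}$, and \eqref{eq:gain} gives $m_{f_{j+1}}(s_2)-m_{f_{j+1}}(s_1)\le0.9M+3$. By convexity,
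\[
\nu_{f_{j+1}}(\tau_{j+1})\le\frac{0.9n\ell^3+3}{\ell^3-C}\le0.91n\le0.92\kappa_j .
\]
This is property (2).

\smallskip
\textbf{Step 6.} \emph{The ball stays small in the new coordinate.}

Let $\rho=\sup_{U^-}|f_{j+1}|$. For $p\in B_{R_j}$ we can write
\[
W^-(p)=\prod_{t\in U^-,\ f_j(t)=x_j(p)}\big(x_{j+1}(p)-f_{j+1}(t)\big).
\]
If we had $|x_{j+1}|>\rho$ everywhere on $\gamma$, the winding number of $W^-$ on $\gamma$ would be $k^-$ times that of $x_{j+1}$. But it equals one. So $|x_{j+1}|\le\rho$ at some point of $\gamma$, and there $|W^-|\le(2\rho)^{k^-}$. By \eqref{eq:harnack} and the product formula,
\[
|x_{j+1}|\le\rho\big(1+2e^{C\ell^4}\big)\le\rho e^L\quad\text{on }B_{R_{j+1}} .
\]
Finally, $\log\rho\le m_{f_{j+1}}(\sigma_j+L)\le m_{f_{j+1}}(\sigma_{j+1})-L$. This is property (3).
\end{proof}

\subsection{Proof of Theorems~\ref{main1} and~\ref{main3}}

The function $F$ has at most countably many critical values and omits at most one value. Let $a$ be any other value. The components of $F^{-1}(a)$ are simply connected by Proposition~\ref{prop:limit} and Lemma~\ref{lem:limit}. They satisfy \eqref{eq:area} by Lemma~\ref{lem:lelong}, so they are biholomorphic to $\C$ by Lemma~\ref{lem:type}.

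By Theorem~\ref{th:nishino}, $F=h\circ G$, where $G$ is a component of an automorphism. We may assume $G(0)=0$. Since $Z$ is connected and $dF\ne0$ on $Z$, the function $h$ has exactly one zero, which is simple. Restrict to a line through $0$ on which $G$ is non-constant. P\'olya's inequality for compositions \cite{Po} gives $\max_{|\zeta|\le cR}|h(\zeta)|\le\|F\|_R$ for large $R$. So $h$ has order zero, and by Hadamard's theorem it is affine. This proves Theorem~\ref{main3}. Theorem~\ref{main1} follows from it and Lemma~\ref{lem:lelong}. \qed

\section{A disc of slow growth}\label{sec:disc}

Following the idea of Kasahara and Nishino described in \cite{Ste}, we intersect a Fatou--Bieberbach domain with a line. The domain comes from an infinite composition of shears, a standard construction (see \cite{FK}). The point is the choice of the coefficients.

\begin{proof}[Proof of Theorem~\ref{main2}]
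We use the maximum norm on $\C^2$. Put $\varepsilon_m=\exp(-2^m/m^2)$ and
\[
S_m(x,y)=\begin{cases}(x,\ y+\varepsilon_mx^2)&\text{for odd }m,\\ (x+\varepsilon_my^2,\ y)&\text{for even }m.\end{cases}
\]
Let $\Psi_m=S_1^{-1}\circ\dots\circ S_m^{-1}$.

\smallskip
\textbf{Step 1.} \emph{Growth.}

For large $R$, let $m_0$ be the least index with $\sum_{m>m_0}\varepsilon_m\le1/(4R^2)$. Then $2^{m_0}\le C\log R\,(\log\log R)^2$. On $\{\|p\|\le R\}$, the maps $S_{m_0+1}^{-1}\circ\dots\circ S_m^{-1}$ move points by at most $4R^2\sum_{i>m_0}\varepsilon_i\le1$. They have uniformly bounded Lipschitz constants, since $\sum\varepsilon_m<\infty$, and so they converge uniformly.

Thus $\Psi_m$ converges to an entire map $\Psi$. It has Jacobian $1$, and it is injective as a non-degenerate limit of injective maps. From $1+\|S_m^{-1}(p)\|\le(1+\|p\|)^2$ we get
\[
\log\|\Psi(p)\|\le2^{m_0}\log(1+2R)\le C(\log R)^2(\log\log R)^2\qquad\text{for }\|p\|\le R.
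\]
Let $F$ be the second component of $\Psi$, and let $Z$ be the component of $F^{-1}(0)$ through the origin. It is closed and non-singular. It is simply connected by Lemma~\ref{lem:limit}, and it has the stated growth by Lemma~\ref{lem:lelong}.

\smallskip
\textbf{Step 2.} \emph{Conformal type.}

Let $p\in Z$ and write $\Psi(p)=(t,0)$. By Step~1 the points $\Psi_m^{-1}(t,0)$ form a bounded sequence. Their coordinates are consecutive terms of the sequence
\[
a_{-1}=0,\qquad a_0=t,\qquad a_m=a_{m-2}+\varepsilon_ma_{m-1}^2 .
\]
Suppose that $\log|t|\ge10$, and put $s_m=\sum_{i=1}^m(i^{-2}+2^{-i})<3$. We claim that $|a_m|\ge|a_{m-1}|$ and $\log|a_m|\ge2^m(\log|t|-s_m)$ for all $m\ge0$. This is clear for $m=0$. If it holds for $m-1$, then $\varepsilon_m|a_{m-1}|\ge2$. Hence $|a_m|\ge\varepsilon_m|a_{m-1}|^2/2$, which gives the claim for $m$.

So $a_m\to\infty$, a contradiction. Therefore $t$ is a bounded injective holomorphic function on $Z$, and $Z$ is a disc.
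\end{proof}

Two natural problems are left open.

\begin{question}\
\begin{itemize}
\item Does Theorem~\ref{main1} hold under the assumption $\Theta_Z(R)=O(\log R)$?
\item Is there a non-straightenable curve $Z\cong\C$ for which $\Theta_Z$ grows at most polynomially?
\end{itemize}
\end{question}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:circle}}\label{pf:circle}

On $\Delta_X$ write $u_j$ as the Poisson integral of its boundary values minus the Green potential of its Riesz measure. For $r\le Xe^{-M/2}$, Harnack's inequality bounds the oscillation of the Poisson integral on $|x|=r$ by $5Te^{-M/2}$. The Green function with pole $\zeta$ oscillates on that circle by at most
\[
\log\frac{r+|\zeta|}{\big|r-|\zeta|\big|}.
\]
The integral of this quantity with respect to $\log r$ is at most $\pi^2/2<5$. Now sum over $j$ and average over $\log r$ in an interval of length $M/2$. \qed

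\subsection{Proof of Lemma~\ref{lem:factor}}\label{pf:factor}

In this proof $p$ and $p'$ denote roots of $Q$, possibly over different points of the circle. Let $K_p(\lambda)$ be the component of the lemniscate of $P$ at level $\lambda$ that contains $p$.

\smallskip
\textbf{Step 1.} \emph{The size of $Q$ on a lemniscate of $P$.}

The function $I_P(p,\cdot)$ is an increasing bijection of $\R$. Let $s_p$ be its inverse, and put $\psi_p(\lambda)=I_Q(p,s_p(\lambda))$. Let $D_p(\lambda)$ be the closed disc of radius $e^{s_p(\lambda)}$ about $p$. Let $A_p(\lambda)$ and $B_p(\lambda)$ be the numbers of roots of $Q$ and of $P$ in it. Then $\psi_p'=A_p/B_p\in(0,1]$ almost everywhere. So $\psi_p$ is an increasing $1$-Lipschitz bijection of $\R$. For large $\lambda$ it equals $k\lambda/n$.

Let $e^s$ be the largest distance from $p$ to a point of $K_p(\lambda)$. Lemma~\ref{lem:continuum} gives $|I_P(p,s)-\lambda|\le2n$. Its upper bound, applied to $Q$ and to $P/Q$, gives $\big|\log|Q|-I_Q(p,s)\big|\le3n$ on $\partial K_p(\lambda)$. Hence
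\begin{equation}\label{eq:one}
\big|\log|Q|-\psi_p(\lambda)\big|\le5n\quad\text{on }\partial K_p(\lambda).
\end{equation}
The same lemma shows that
\begin{equation}\label{eq:sandwich}
K_p(\lambda-2n)\subset D_p(\lambda)\subset K_p(\lambda+n).
\end{equation}

\smallskip
\textbf{Step 2.} \emph{Independence of the root.}

Let $\lambda$ be a regular level of $P$. Since $Q$ is a connected braid, the numbers of roots of $Q$ and of $P$ in $K_p(\lambda)$ do not depend on $p$. Combining this with $H$-density, \eqref{eq:sandwich} and $H\ge n$, we get for $\lambda\ge\lambda_0+4H$
\[
A_{p'}(\lambda-4H)\le A_p(\lambda)\le A_{p'}(\lambda+4H),
\]
and likewise for $B$. As both derivatives lie in $(0,1]$,
\[
|\psi_p'(\lambda)-\psi_{p'}'(\lambda)|\le\log\frac{A_{p'}(\lambda+4H)}{A_{p'}(\lambda-4H)}+\log\frac{B_{p'}(\lambda+4H)}{B_{p'}(\lambda-4H)} .
\]
The integral of the right side over $\R$ is at most $16H\log n$. Fix $p'$ and put $\psi=\psi_{p'}$ and $H_1=21H\log3n$. Integrating down from $+\infty$ and using \eqref{eq:one}, we find for all $p$ and all $\lambda\ge\lambda_0+4H$
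\begin{equation}\label{eq:all}
\big|\log|Q|-\psi(\lambda)\big|\le H_1\quad\text{on }\partial K_p(\lambda).
\end{equation}

Over a fixed point of the circle, the function $\log|Q|-\frac kn\max(\log|P|,\lambda)$ is superharmonic outside the sets $K_p(\lambda)$ and tends to $0$ at infinity. So it is non-positive at some point of some $\partial K_p(\lambda)$. With \eqref{eq:all} this gives
\begin{equation}\label{eq:psi}
\psi(\lambda)\le k\lambda/n+H_1\qquad\text{for }\lambda\ge\lambda_0+4H .
\end{equation}

\smallskip
\textbf{Step 3.} \emph{Finding a regular level.}

Let $J\subset(k\lambda_0/n,\infty)$ be an interval of length $CH(\log3n)^2$, with $C$ large, and put $r=\lfloor\log_2k\rfloor+2$. By \eqref{eq:psi} and the Lipschitz property, there are regular levels $\lambda_0+4H<\lambda_1<\dots<\lambda_r$ of $P$ with
\[
\psi(\lambda_i)\in J\qquad\text{and}\qquad\psi(\lambda_{i+1})-\psi(\lambda_i)>2H_1 .
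\]
Let $d_i$ be the number of roots of $Q$ in $K_p(\lambda_i)$. Each $d_i$ divides the next one, and all are at most $k$. So $d_i=d_{i+1}$ for some $i$.

Let $\psi(\lambda_i)+H_1<\lambda<\psi(\lambda_{i+1})-H_1$. By \eqref{eq:all}, the set $\lem_Q(\lambda)$ contains every $K_p(\lambda_i)$ and avoids every $\partial K_p(\lambda_{i+1})$. Each of its components contains a root of $Q$, so it has exactly $k/d_i$ components. Thus, over every point of the circle, $N_Q$ is constant on this open interval of levels. All levels in the interval are therefore regular for $Q$. \qed

\subsection{Proof of Lemma~\ref{lem:window}}\label{pf:window}

Write $m=m_f$, $\nu=\nu_f$ and $\overline m(s)=\mean{\log|f|}_{e^s}$. Apply Harnack's inequality to $m(s)$ minus the Poisson integral of $\log|f|$ on $\Delta_{e^s}$. It gives
\begin{equation}\label{eq:mmbar}
0\le m(s)-\overline m(s)\le3\big(m(s)-m(s-1)\big)\le3\nu(s).
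\end{equation}
The interval $[\sigma,\tau]$ contains more than $1000\log\kappa$ consecutive intervals of length $\Lambda$, and $1\le\nu\le\kappa$ on it. So on one of them, say $[s_0,s_0+\Lambda]$, we have $0.999\kappa'\le\nu\le\kappa'$ for some $\kappa'\le\kappa$.

Let $s_0+0.1\Lambda\le s\le s_0+0.9\Lambda$. By \eqref{eq:jensen} and \eqref{eq:mmbar}, the number of zeros of $f$ in $\Delta_{e^s}$ lies between $(0.999-30/\Lambda)\kappa'$ and $(1+30/\Lambda)\kappa'$. For large $\Lambda$ it thus lies in $[0.998\kappa',1.002\kappa']$.

Apply Lemma~\ref{lem:circle} to $\log|f|$ on the disc of radius $e^{s_0+0.9\Lambda}$, with $M=0.1\Lambda$. We obtain $s_1\in[s_0+0.8\Lambda,s_0+0.85\Lambda]$ such that $\log|f|\ge m(s_1)-\kappa'$ on $|t|=e^{s_1}$. Put
\[
\log X_-=m(s_0+0.1\Lambda)+1,\qquad\log X_+=m(s_1)-2\kappa' .
\]
Then $U_{X_-}$ contains the closed disc of radius $e^{s_0+0.1\Lambda}$, and $U_{X_+}\subset\Delta_{e^{s_1}}$. The degree $k(X)$ is the number of zeros of $f$ in $U_X$, so the bounds on the degrees follow. Finally, $\log(X_+/X_-)\ge0.69\kappa'\Lambda-3\kappa'\ge n\Lambda/2$. \qed

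\subsection{Proof of Lemma~\ref{lem:divisor}}\label{pf:divisor}

Fix a unit vector $\mathbf e\in\C^2$; all estimates are uniform in $\mathbf e$. Let $\zeta_i$ be the zeros of $\zeta\mapsto F(\zeta\mathbf e)$. They avoid a fixed disc about $0$. By \eqref{eq:growth} and Jensen's formula, at most $C\log(2+t)$ of them lie in $\Delta_t$. By Hadamard's theorem, $F(\zeta\mathbf e)=\prod_i(1-\zeta/\zeta_i)$.

The zeros of $u(\zeta)=W(\zeta\mathbf e)/W(0)$ are among the $\zeta_i$. Let $\Pi$ be the product of the factors $1-\zeta/\zeta_i$ over the zeros of $u$ in $\Delta_{r/2}$. Each factor has modulus greater than $1$ on $|\zeta|=r$, so $|u/\Pi|\le e^T$ on $\Delta_r$. The function $u/\Pi$ has no zero in $\Delta_{r/2}$ and equals $1$ at the origin. The Borel--Carath\'eodory inequality gives
\[
\big|\log(u/\Pi)\big|\le8T|\zeta|/r\qquad\text{for }|\zeta|\le r/4 .
\]
For $|\zeta|\le r/T$ it follows that $|u|\le e^8\prod_i(1+r/|\zeta_i|)\le e^{C(\log r)^2}$. This is the first claim.

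The factors of $F(\zeta\mathbf e)$ that are missing from $\Pi$ have $|\zeta_i|\ge\min(s,r/2)$. The sum of $1/|\zeta_i|$ over them tends to $0$ as $s\to\infty$. This proves the second claim. \qed

\begin{thebibliography}{99}

\bibitem{AM73} S.~S. Abhyankar and T.~T. Moh, \emph{Newton--Puiseux expansion and generalized Tschirnhausen transformation I, II}, J. Reine Angew. Math. 260 (1973), 47--83; 261 (1973), 29--54.

\bibitem{AM75} S.~S. Abhyankar and T.~T. Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. 276 (1975), 148--166.

\bibitem{Ah} L.~V. Ahlfors, \emph{Conformal invariants}, McGraw-Hill, 1973.

\bibitem{BKW} S. Baader, F. Kutzschebauch and E.~F. Wold, \emph{Knotted holomorphic discs in $\C^2$}, J. Reine Angew. Math. 648 (2010), 69--73.

\bibitem{Bi} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964), 289--304.

\bibitem{BF} G.~T. Buzzard and J.~E. Forn\ae ss, \emph{An embedding of $\C$ in $\C^2$ with hyperbolic complement}, Math. Ann. 306 (1996), 539--546.

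\bibitem{FGR} F. Forstneri\v c, J. Globevnik and J.-P. Rosay, \emph{Non straightenable complex lines in $\C^2$}, Ark. Mat. 34 (1996), 97--101.

\bibitem{FK} F. Forstneri\v c and F. Kutzschebauch, \emph{The first thirty years of Anders\'en--Lempert theory}, arXiv:2111.08802.

\bibitem{Le} P. Lelong, \emph{Fonctions enti\`eres ($n$ variables) et fonctions plurisousharmoniques d'ordre fini dans $\C^n$}, J. Analyse Math. 12 (1964), 365--407.

\bibitem{LG} P. Lelong and L. Gruman, \emph{Entire functions of several complex variables}, Springer, 1986.

\bibitem{NR} W. Neumann and L. Rudolph, \emph{Unfoldings in knot theory}, Math. Ann. 278 (1987), 409--439; corrigendum, 282 (1988), 349--351.

\bibitem{Ni2} T. Nishino, \emph{Nouvelles recherches sur les fonctions enti\`eres de plusieurs variables complexes (II). Fonctions enti\`eres qui se r\'eduisent \`a celles d'une variable}, J. Math. Kyoto Univ. 9 (1969), 221--274.

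\bibitem{Ni3} T. Nishino, \emph{Nouvelles recherches sur les fonctions enti\`eres de plusieurs variables complexes (III). Sur quelques propri\'et\'es topologiques des surfaces premi\`eres}, J. Math. Kyoto Univ. 10 (1970), 245--271.

\bibitem{Po} G. P\'olya, \emph{On an integral function of an integral function}, J. London Math. Soc. 1 (1926), 12--15.

\bibitem{Ru} L. Rudolph, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. 337 (1982), 113--118.

\bibitem{Ste} J.-L. Stehl\'e, \emph{Plongements du disque dans $\C^2$}, S\'eminaire Pierre Lelong 1970--1971, Lecture Notes in Math. 275, Springer, 1972, 119--130.

\bibitem{Sto} W. Stoll, \emph{The growth of the area of a transcendental analytic set I, II}, Math. Ann. 156 (1964), 47--78 and 144--170.

\bibitem{Su} M. Suzuki, \emph{Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\C^2$}, J. Math. Soc. Japan 26 (1974), 241--257.

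\end{thebibliography}

\end{document}
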